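\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Steady Ricci solitons with integrable curvature]{Existence and rigidity of steady Ricci solitons\\ with integrable curvature}
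\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we study complete gradient steady Ricci solitons with integrable curvature, without assumptions on its sign. In dimension three the nonflat ones are quotients of $\R\times\Sigma^2$, where $\Sigma^2$ is the cigar. In every dimension $n\geq4$ we construct examples with linear volume growth, exponential curvature decay, holonomy $SO(n)$ and arbitrarily large Betti numbers. Some of them are asymptotic to the product of the cigar with a flat torus. The examples carry a static circle action whose orbits have, at infinity, any prescribed length $\ell<4\pi$, where $4\pi$ is the circumference of the cigar. This range is optimal: we prove that $\ell>4\pi$ is impossible and that $\ell=4\pi$ forces the cigar to split off.
\end{abstract}

\maketitle

\section{Introduction and main results}

A gradient steady Ricci soliton is a connected Riemannian manifold $(M^n,g)$ with a smooth potential $f$ such that
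\begin{equation}\label{soliton}
\Ric+\nabla^2f=0 .
\end{equation}
Such metrics move by diffeomorphisms under the Ricci flow, and they model its slowly forming singularities. By Hamilton's identity $R+|\nabla f|^2$ is constant, and we call the soliton \emph{normalized} if the constant is $1$. Every complete soliton which is not Ricci flat can be normalized by scaling.

In dimension two the only complete nonflat example is Hamilton's cigar $\Sigma^2$. Its normalized form is
\[
g=dr^2+4\tanh^2(r/2)\,d\theta^2,\qquad f=-2\log\cosh(r/2),
\]
and it is asymptotic to a cylinder of circumference $4\pi$.

In dimension three there are also the Bryant soliton, which is the only nonflat noncollapsed example by Brendle \cite{Brendle}, and the flying wings of Lai \cite{Lai}. Catino, Mastrolia and Monticelli \cite{CMM} classified the solitons with small total scalar curvature: a complete three dimensional steady soliton with
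\begin{equation}\label{decay}
\liminf_{r\to+\infty}\frac1r\int_{B_r(o)}R=0
\end{equation}
is a quotient of $\R^3$ or of $\R\times\Sigma^2$. This covers all solitons with less than quadratic volume growth.

In higher dimensions the analogous result is proved in \cite{CMM} assuming nonnegative sectional curvature, improving on Deruelle \cite{Deruelle}. Without a sign condition there are results on the geometry at infinity of solitons with rapidly decaying curvature, see Munteanu, Sung and Wang \cite{MSW} and Hsiao \cite{Hsiao}. There are also further examples, namely Sch\"afer's K\"ahler solitons on crepant resolutions of $(\mathbb C\times D)/\Gamma$, with $D$ a compact Calabi--Yau manifold \cite{Schafer}. To our knowledge, all known steady solitons with linear volume growth are locally products of a K\"ahler soliton and a Ricci flat manifold. One may therefore hope that in dimension four the classification survives, once the K\"ahler examples are added to the list.

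We show that this is not the case, and we find a sharp condition under which the rigidity of the cigar does survive. A normalized soliton is called \emph{asymptotically cylindrical} if, outside a compact set, it is diffeomorphic to $(r_0,+\infty)\times Y$, with $(Y,g_Y)$ closed and flat, in such a way that $g-(dr^2+g_Y)$ and $f+r$ are $O(e^{-r})$ together with two derivatives. An effective isometric circle action is called \emph{static} if it preserves $f$, has a fixed point, and the distribution orthogonal to its orbits is integrable. It has \emph{circumference} $\ell$ if the length of the orbits tends to $\ell$ at infinity.

\begin{theorem}\label{TH_exist}
Let $n\geq4$ and $0<\ell<4\pi$. For every integer $N\geq1$ there is a complete normalized gradient steady Ricci soliton $(M^n_N,g,f)$ such that:
\begin{itemize}
\item[(i)] it is asymptotically cylindrical over a torus; in particular it has linear volume growth, $|\mathrm{Rm}|=O(e^{-r})$, and $0<R\in L^1(M_N)$;
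\item[(ii)] its holonomy group is $SO(n)$, so that it is neither locally K\"ahler nor locally a product;
\item[(iii)] $\pi_1(M_N)=\Z$ and $b_{n-2}(M_N)=(n-2)N$;
\item[(iv)] it carries a static circle action of circumference $\ell$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{TH_rigid}
Let $(M^n,g,f)$ be a complete normalized gradient steady Ricci soliton with $f\to-\infty$ and $R\to0$ at infinity. If it carries a static circle action of finite circumference $\ell$, then $\ell\leq4\pi$. If $\ell=4\pi$, then $M^n$ is a quotient of the product of $\Sigma^2$ with a Ricci flat manifold.
\end{theorem}

Thus, for $n\geq4$ and with no curvature assumption, the cigar is rigid at $\ell=4\pi$, while infinitely many topological types occur for every smaller value of $\ell$.

The Bryant soliton is determined by its geometry at infinity, see \cite{Brendle} and the recent \cite{ChanLai}. The same construction shows that this fails for the cigar times a torus.

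\begin{theorem}\label{TH_same}
Let $n\geq4$. For every large $N$ there are a complete normalized gradient steady Ricci soliton satisfying \emph{(i)--(iii)} and a flat torus $T^{n-2}$ with the following property. Outside compact sets the soliton can be identified with $\Sigma^2\times T^{n-2}$, so that the two metrics and the two potentials differ by $O(e^{-r})$.
\end{theorem}

Passing to universal covers we reach the borderline of condition \eqref{decay}.

\begin{cor}\label{COR}
For every $n\geq4$ there is a simply connected complete gradient steady Ricci soliton of dimension $n$ with bounded curvature, positive scalar curvature, holonomy $SO(n)$, quadratic volume growth and infinite topological type.
\end{cor}

\begin{rem}
The manifold $M_N$ is the $N$-fold cyclic cover of $M_1$. In dimension four it retracts onto a necklace of $2N$ two-spheres. We do not know whether there are simply connected, asymptotically cylindrical, four dimensional solitons with arbitrarily large $b_2$, and we make no uniqueness claim for our examples.
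\end{rem}

Our main tool is the following form of the soliton equation for diagonal metrics invariant under an $(n-2)$-torus:
\[
\Delta w=\eps e^{\Phi},\qquad \dv(w\nabla u_j)=0,\qquad \Delta\Phi=-\sum_j|\nabla u_j|^2 .
\]
It is posed on a flat half cylinder, and each equation is linear once the other unknowns are given. The remaining components of \eqref{soliton} form a holomorphic function, which we show to vanish.

For $\eps=0$ the system is solved by the periodic Schwarzschild metrics of Myers \cite{Myers} and Korotkin and Nicolai \cite{KN}, and by their higher dimensional versions due to Khuri, Reiris, Weinstein and Yamada \cite{KRWY}. These are Ricci flat, with a Kasner end. For $\eps>0$ we replace that end by an explicit cylindrical one, known in string cosmology \cite{Mueller}. The closest recent work is the construction of positive Einstein metrics on closed four-manifolds with large $b_2$ by Ozuch \cite{Ozuch}, Chu and Stern \cite{ChuStern} and Broder and Lafuente \cite{BL}; see also Li and Sun \cite{LiSun}. In \cite{Ozuch} the periodic Schwarzschild metric appears as a blow-up limit. We do not use the results of those papers. The proof of Theorem \ref{TH_rigid} compares a gradient with that of the model, a familiar device for static metrics (see e.g.\ \cite{BM}).

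We derive the system in Section \ref{SecRed} and solve it in Section \ref{SecSolve}. Theorems \ref{TH_exist} and \ref{TH_same} are proved in Section \ref{SecExist}, and Theorem \ref{TH_rigid} in Section \ref{SecRigid}. Two estimates of potential theory are left to the Appendix.

\section{A reduced system for solitons with torus symmetry}\label{SecRed}

Let $m=n-2$. On the half cylinder $\{(s,z): s>0,\ z\in\R/2\pi\Z\}$ we set $\zeta=s+iz$. Until Section \ref{SecRigid}, the operators $\nabla$, $\Delta$ and $\dv$ applied to functions of $(s,z)$ are the flat ones. Given $\eps>0$ and functions $w>0$, $\Phi$, $u_1,\dots,u_m$, we consider
\begin{equation}\label{ansatz}
g=e^{2\nu}(ds^2+dz^2)+\sum_{j=1}^me^{2u_j}d\theta_j^2,\qquad e^{2\nu}=\frac{\eps e^\Phi}{w},\qquad f=\sum_{j=1}^m u_j-\log w,
\end{equation}
with $\theta_j\in\R/2\pi\Z$.

\begin{proposition}\label{PR_red}
Suppose that
\begin{equation}\label{system}
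\Delta w=\eps e^{\Phi},\qquad \dv(w\nabla u_j)=0,\qquad \Delta\Phi=-\sum_j|\nabla u_j|^2 .
\end{equation}
Then $Q:=w_{\zeta\zeta}-\Phi_\zeta w_\zeta+w\sum_j(u_j)_\zeta^2$ is holomorphic. If $Q\equiv0$, then \eqref{ansatz} is a normalized steady soliton.
\end{proposition}

\begin{proof}
The first equation gives $w_{\zeta\zeta\bar\zeta}=\Phi_\zeta w_{\zeta\bar\zeta}$. Using the third one,
\[
Q_{\bar\zeta}=\sum_j(u_j)_\zeta\Big(w_\zeta(u_j)_{\bar\zeta}+w_{\bar\zeta}(u_j)_\zeta+2w(u_j)_{\zeta\bar\zeta}\Big),
\]
which vanishes by the second one.

Let $\hat g=e^{2\nu}(ds^2+dz^2)$, with Gauss curvature $K$. By the warped product formulas, $\Ric+\nabla_g^2f$ has no mixed components, its $(\theta_j,\theta_j)$ component is $-e^{2u_j-2\nu}w^{-1}\dv(w\nabla u_j)$, and its restriction to the base is
\[
K\hat g-\nabla^2_{\hat g}\log w-\sum_jdu_j\otimes du_j .
\]
This tensor has trace $-e^{-2\nu}(\Delta\Phi+\sum_j|\nabla u_j|^2)$ and $(\zeta,\zeta)$ component $-Q/w$. Hence \eqref{soliton} holds. Finally,
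\[
R+|\nabla f|_g^2=-\Delta_gf+|\nabla f|_g^2=-e^{-2\nu}w^{-1}\dv(w\nabla f)=e^{-2\nu}w^{-1}\Delta w=1.\qedhere
\]
\end{proof}

We now describe the Ricci flat model. Let $m\geq2$, and divide the circle $\{s=0\}$ into consecutive open arcs $I_j=(z_{j-1},z_j)$, $j\in\Z/m\Z$. The $j$-th circle of the torus will collapse over $I_j$. Set
\[
p_j=\frac{|I_j|}{2\pi},\qquad q=\sum_jp_j^2,\qquad \cZ=\{(0,z_j)\}_j,\qquad d(x)=\min\{1,\operatorname{dist}(x,\cZ)\}.
\]
We call the points of $\cZ$ \emph{corners}. When we speak of regularity across $s=0$, functions are extended evenly in $s$. For $x\notin\cZ$, let $|F|_{k,x}$ be the $C^{k,1/2}$ norm of $y\mapsto F(x+d(x)y)$ on the disc $|y|\leq1/2$. With $K_0$ the modified Bessel function, let
\[
G(s,z)=\frac1{2\pi}\Big(\log s-2\sum_{l\geq1}K_0(ls)\cos lz\Big),\qquad U_j(s,z)=\int_{I_j}G(s,z-z')\,dz' .
\]

\begin{lemma}\label{LE_model}
There is a function $\Phi_0$ such that $(w,u_j,\Phi)=(s,U_j,\Phi_0)$ solves \eqref{system} with $\eps=0$ and $Q=0$. Set $\sigma_j=s\,\partial_sU_j$ and $E=e^{\Phi_0}/s$. The following hold, and the constants in \emph{(a)} and \emph{(b)} depend only on $m$.
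\begin{itemize}
\item[(a)] $\sum_jU_j=\log s$. For $s\geq1/2$, the functions $U_j-p_j\log s$ and $\Phi_0-q\log s$ are $O(e^{-s})$ together with three derivatives.
\item[(b)] For $s\leq3$ one has $|\sigma_j|_{1,x}+d\,|\partial_zU_j|_{1,x}+d^{3/2}|E|_{1,x}\leq C$.
\item[(c)] Near $I_j$ the functions $U_j-\log s$, $U_i$ for $i\neq j$, and $\log E$ are smooth. Moreover $2(U_j-\log s)-\log E$ is constant on $I_j$.
\item[(d)] Near the corner $(0,z_j)$, with $t=z-z_j$ and $\rho=\sqrt{s^2+t^2}$, the functions $U_j-\frac12\log(\rho+t)$, $U_{j+1}-\frac12\log(\rho-t)$, the remaining $U_i$, and $\log(\rho E)$ are Lipschitz.
\end{itemize}
\end{lemma}

The proof is in the Appendix. The uniformity with respect to the arcs is what allows us to reach every $\ell<4\pi$.

\section{Solutions of the reduced system}\label{SecSolve}

In this section $C$ denotes constants that depend only on $m$. Let $\X$ and $\Y$ be the Banach spaces of even functions with norms
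\[
\|u\|_\X=\sup_x e^{|s|/2}\big(|u(x)|+d^{1/2}|\nabla u|_{1,x}\big),\qquad \|F\|_\Y=\sup_xe^{|s|/2}d^{3/2}|F|_{0,x}.
\]
Functions in $\X$ are $1/2$-H\"older continuous, also at the corners. Fix a smooth cutoff $0\leq\chi(s)\leq1$, equal to $0$ for $s\leq1$ and to $1$ for $s\geq2$. For $k=2,3,4$ let
\[
L_k=\partial_s^2+\frac{k-2}{s}\partial_s+\partial_z^2,\qquad h_2=\chi s,\quad h_3=\chi\log s,\quad h_4=\chi/s .
\]
Set $\hat U_j=U_j-p_jh_3$. For even $u$ one has $u_s/s=\int_0^1u_{ss}(\tau s,z)\,d\tau$. Together with Lemma \ref{LE_model}, this gives
\begin{equation}\label{products}
\|u_s/s\|_\Y+\|\nabla\hat U_j\cdot\nabla u\|_\Y\leq C\|u\|_\X,\qquad \|\nabla u\cdot\nabla v\|_\Y\leq C\|u\|_\X\|v\|_\X .
\end{equation}
The next lemma is also proved in the Appendix.

\begin{lemma}\label{LE_linear}
For $k=2,3,4$, the map $(u,c)\mapsto L_k(u+ch_k)$ is an isomorphism from $\X\times\R$ onto $\Y$. The norm of its inverse is bounded in terms of the number of corners only.
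\end{lemma}

Let $0<\eta\leq1/20$. Let $\K$ be the set of pairs $\varphi=(\varphi_0,\varphi_1)$ such that
\[
\varphi_0=\varphi_0(s)\text{ is $\eta$-Lipschitz and vanishes on }[0,1],\qquad \|\varphi_1\|_\X\leq\eta .
\]
It is convex, and compact for locally uniform convergence. Given $\eps\in[0,\eps_0]$ and $\varphi\in\K$, we put $\Phi=\Phi_0+\varphi_0+\varphi_1$ and solve the three equations in \eqref{system} one after the other. We first choose $\eta$ small depending on $m$, and then $\eps_0$ small depending on $m$ and $\eta$.

\subsection{The equation for $w$}
Define $w_0(s)$ by
\[
w_0''=\eps\chi s^qe^{\varphi_0},\qquad w_0=s\ \text{ on }[0,1],
\]
and set $V=w_0''/w_0$ and $b=w_0'/w_0-1/s$. Then $w_0\geq s$ and $b\geq0$. On each bounded interval $w_0-s=O(\eps)$ in $C^{2,1}$, uniformly in $\varphi$ and in the arcs. We claim that
\begin{equation}\label{Vb}
0\leq V\leq16\eta^2,\qquad 0\leq b\leq4\eta .
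\end{equation}
Indeed, $|(\log w_0'')'|\leq2\eta$ for $s\geq1/\eta$. So for $s\geq2/\eta$
\[
w_0(s)\geq\int_{s-1/\eta}^s(s-t)w_0''(t)\,dt\geq\frac{w_0''(s)}{2e^2\eta^2},
\]
while for $s\leq2/\eta$ it suffices to take $\eps_0$ small. The bound on $b$ then follows from $b'=V-b^2-2b/s$.

The Lipschitz constants of $V$ and $b$ are at most $C\eta^2$ and $C\eta$ respectively, and $w_0\leq se^{4\eta s}$. Splitting $[1,\infty)$ into a bounded interval and a tail, we may also assume that
\begin{equation}\label{small}
\|e^{-s/2}b\|_{C^1([1,\infty))}+\Big\|\frac1{w_0}-\frac1s\Big\|_{C^1([1,\infty))}+\int_1^\infty\Big(\frac1{s^2}-\frac1{w_0^2}\Big)ds\leq\eta^2 .
\end{equation}

We look for $w=w_0(1+\xi)+c\chi$ with $(\xi,c)\in\X\times\R$. The equation $\Delta w=\eps e^\Phi$ becomes
\begin{equation}\label{eqxi}
L_4\xi+2b\,\xi_s+V\xi+c\,\frac{\chi''}{w_0}=\frac{\eps e^\Phi}{w_0}-V .
\end{equation}
Since $L_4h_4=\chi''/s$, the left-hand side differs from $L_4(\xi+ch_4)$ by an operator of norm at most $C\eta$. For $s\geq2$ the right-hand side equals $V(e^{\Phi_0-q\log s+\varphi_1}-1)$. For $s\leq3$ it is $O(\eps d^{-3/2})$ in the scaled H\"older norm, by Lemma \ref{LE_model}(b). Its $\Y$ norm is therefore at most $C\eta^2$. By Lemma \ref{LE_linear}, equation \eqref{eqxi} has a unique solution, and $\|\xi\|_\X+|c|\leq C\eta^2$.

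Setting $w_*=w_0+c\chi$, we have
\begin{equation}\label{wstar}
w=w_*e^\omega,\qquad \|\omega\|_\X\leq C\eta^2,\qquad w_*\geq s/2 .
\end{equation}
Moreover $b_*:=(\log(w_*/s))'$ vanishes on $[0,1]$ and differs from $b$ by at most $C\eta^2$ in the Lipschitz norm.

\subsection{The equation for $u_j$}
Let
\[
\cL u=w^{-1}\dv(w\nabla u)=L_3u+b_*u_s+\nabla\omega\cdot\nabla u,\qquad h(s)=\chi(s)\int_1^s\frac{dt}{w_*(t)} .
\]
For $s\geq2$ one has $\cL h=\omega_s/w_*$ and $L_3h_3=0$, while on $[1,2]$ the function $h$ is $C\eta^2$-close to $h_3$ in $C^3$. Thus $\|\cL h-L_3h_3\|_\Y\leq C\eta^2$. By \eqref{products}, the map $(y,c)\mapsto\cL(y+ch)$ is within $C\eta$ of the isomorphism of Lemma \ref{LE_linear} with $k=3$. Since $L_3U_j=0$,
\[
\cL(\hat U_j+p_jh)=b_*\partial_s\hat U_j+\nabla\omega\cdot\nabla\hat U_j+p_j(\cL h-L_3h_3).
\]
The $\Y$ norm of this function is at most $C\eta^2$; for the first term we use \eqref{small} and $\hat U_j=O(e^{-s})$. Hence there is a unique $(y_j,a_j)\in\X\times\R$ such that
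\begin{equation}\label{uj}
u_j=\hat U_j+a_jh+y_j
\end{equation}
solves $\cL u_j=0$, and $\|y_j\|_\X+|a_j-p_j|\leq C\eta^2$.

\subsection{The equation for $\Phi$}
Write $\sum_j(|\nabla U_j|^2-|\nabla u_j|^2)=F_0+F_1$, where
\begin{align*}
F_0&=\sum_j\big(p_j^2(h_3')^2-a_j^2(h')^2\big),\\
F_1&=-\sum_j\Big(2(a_jh'-p_jh_3')\,\partial_s\hat U_j+2a_jh'\,\partial_sy_j+\nabla y_j\cdot(2\nabla\hat U_j+\nabla y_j)\Big).
\end{align*}
The function $F_0$ depends only on $s$, vanishes on $[0,1]$, and satisfies $|F_0|\leq Cs^{-2}$. By \eqref{products}, \eqref{small} and the estimates above,
\[
\int_0^\infty|F_0|\,ds+\|F_1\|_\Y\leq C\eta^2 .
\]
Let $(\psi_1,c')\in\X\times\R$ solve $L_2(\psi_1+c'h_2)=F_1$, and set
\[
\psi_0(s)=c'h_2(s)+\int_0^s(s-t)F_0(t)\,dt,\qquad \T(\eps,\varphi)=(\psi_0,\psi_1).
\]
Then $\Delta(\Phi_0+\psi_0+\psi_1)=-\sum_j|\nabla u_j|^2$.

\begin{proposition}\label{PR_fixed}
There are $\eta,\eps_0>0$, depending only on $m$, such that $\T$ maps $[0,\eps_0]\times\K$ continuously into $\K$. For every $\eps\in(0,\eps_0]$ the map $\T(\eps,\cdot)$ has a fixed point, and every fixed point gives a solution of \eqref{system} which is smooth for $s>0$.
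\end{proposition}

\begin{proof}
The Lipschitz constant of $\psi_0$ and the norm $\|\psi_1\|_\X$ are at most $C\eta^2$, which is less than $\eta$ for $\eta$ small. Along a convergent sequence of data, the solutions of the three linear problems are bounded in $\X\times\R$. They subconverge in $C^2_{\rm loc}$ away from the corners to solutions of the limit problems, and these are unique. So $\T$ is continuous, as are $w$, $y_j$, $a_j$ and $c'$. The Schauder--Tychonoff theorem gives a fixed point, and interior elliptic regularity gives smoothness.
\end{proof}

\section{Existence: proof of Theorems \ref{TH_exist} and \ref{TH_same}}\label{SecExist}

Let $\cF$ be the set of $(\eps,\varphi)$ with $0<\eps\leq\eps_0$ and $\T(\eps,\varphi)=\varphi$. We fix an element of $\cF$ and the corresponding solution of \eqref{system}. For $s\leq1$ it has the form
\[
w=sW,\qquad u_j=U_j+y_j,\qquad \Phi=\Phi_0+\varphi_1,
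\]
where $W=1+\xi\in[1/2,2]$. For $s\geq2$, the functions $\log w$, $u_j$, $\Phi$ differ by $O(e^{-s/2})$ in $C^2$ from $\log w_*$, $a_jh$ and $\Phi_*:=q\log s+\varphi_0$. By construction,
\begin{equation}\label{ode}
w_*''=\eps e^{\Phi_*},\qquad \Phi_*''=-\frac{\sum_ja_j^2}{w_*^2},\qquad h'=\frac1{w_*}\qquad(s\geq2).
\end{equation}
The integral of $w\,\partial_su_j$ over the circle $\{s=\text{const}\}$ does not depend on $s$. Letting $s\to\infty$ and $s\to0$, we find
\begin{equation}\label{flux}
a_j=\frac1{2\pi}\int_{I_j}W(0,z)\,dz\in[p_j/2,2p_j].
\end{equation}

\subsection{The vanishing of $Q$}
By \eqref{ode}, the quantity
\[
J=w_*''-\Phi_*'w_*'+\frac{\sum_ja_j^2}{w_*}
\]
is a real constant for $s\geq2$. Also $4Q=J+O(w_0e^{-s/2})$, so $4Q\to J$ as $s\to\infty$.

For $s\leq1$ we use $(\Phi_0)_\zeta=2s\sum_j(U_j)_\zeta^2$ to write
\[
Q=W_\zeta+sW_{\zeta\zeta}-s(\Phi_0)_\zeta W_\zeta-(\varphi_1)_\zeta w_\zeta+sW\sum_j\big(2(U_j)_\zeta+(y_j)_\zeta\big)(y_j)_\zeta .
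\]
The functions $s(U_j)_\zeta$ and $s(\Phi_0)_\zeta$ are bounded, so $|Q|\leq Cd^{-1/2}$. Furthermore $Q$ is continuous up to $I_j$, where, by evenness,
\begin{equation}\label{Qrod}
Q=-\frac i4\,W\,\partial_z\big(\log W-\varphi_1+2y_j\big).
\end{equation}
This is purely imaginary. By Schwarz reflection $Q$ extends to the whole cylinder minus $\cZ$, and the corners are removable singularities. The extension is bounded, hence constant. It is imaginary on $\{s=0\}$ and real at infinity, so
\[
Q\equiv0,\qquad J=0.
\]

\subsection{Smoothness on the axes}\label{SubSmooth}
By \eqref{Qrod} and Lemma \ref{LE_model}(c), the function $e^{u_j}/(se^\nu)$ extends to a positive constant on $I_j$. Adding a constant $\gamma_j$ to $u_j$ does not affect \eqref{system} or $Q$, and we choose $\gamma_j$ so that this ratio is $1$ on $I_j$. From now on $g$ is defined with $u_j+\gamma_j$ in place of $u_j$.

Let $M_1$ be obtained from $[0,\infty)\times(\R/2\pi\Z)\times T^m$ by collapsing the $j$-th circle over $\overline{I_j}$. Near the corner $(0,z_j)$ set $\alpha^2=\rho+t$ and $\beta^2=\rho-t$. We take $\alpha e^{i\theta_j}$, $\beta e^{i\theta_{j+1}}$ and the remaining angles as coordinates on $M_1$. Since $s=\alpha\beta$ and $ds^2+dz^2=2\rho(d\alpha^2+d\beta^2)$,
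\[
g=A(d\alpha^2+d\beta^2)+A_j\alpha^2d\theta_j^2+A_{j+1}\beta^2d\theta_{j+1}^2+\sum_{i\neq j,j+1}A_i\,d\theta_i^2 .
\]
Functions in $\X$ have gradient $O(\rho^{-1/2})$, so they are Lipschitz in $(\alpha,\beta)$. By Lemma \ref{LE_model}(d), all the coefficients are positive Lipschitz functions of $(\alpha,\beta)$. By the choice of the constants, $A_j=A$ for $\alpha=0$ and $A_{j+1}=A$ for $\beta=0$. The tensor $\alpha^2d\theta_j^2$ is bounded and has derivatives $O(1/\alpha)$ in our coordinates, so $(A_j-A)\alpha^2d\theta_j^2$ is Lipschitz, and likewise for $\beta$. Hence $g$ is a Lipschitz metric. The same argument applies over $I_j$, with coordinates $se^{i\theta_j}$, $z$ and the remaining angles. The potential, which equals $\sum_jy_j-\log W$ plus a constant for $s\le1$, is also Lipschitz.

By Proposition \ref{PR_red}, the equations \eqref{soliton} and $\Delta_gf=|\nabla f|_g^2-1$ hold outside a finite union of submanifolds of codimension two. In coordinates, each of their terms is bounded or is a first derivative of a bounded function. So they hold weakly everywhere.

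We now argue as in \cite{DK}. Harmonic coordinates are of class $W^{2,p}$ for all $p<\infty$. In these coordinates the equations read
\[
g^{ab}\partial_a\partial_bf=|\nabla f|^2_g-1,\qquad g^{ab}\partial_a\partial_bg_{kl}=2\partial_k\partial_lf+(\text{terms quadratic in }\partial g,\partial f).
\]
Using them alternately gives $f,g\in W^{k,p}$ for all $k$. Thus $(M_1,g,f)$ is a smooth normalized steady soliton. Each circle factor of $T^m$ acts by a static action.

\subsection{The geometry of the end}\label{SubEnd}
For $s\geq2$ set
\[
e^{2\nu_*}=\frac{\eps e^{\Phi_*}}{w_*},\qquad dr=e^{\nu_*}ds,\qquad \Omega=w_*e^{\nu_*},\qquad a_0=w_*\nu_*'=\tfrac12(w_*\Phi_*'-w_*').
\]
By \eqref{ode} and $J=0$, the function $a_0$ is constant. The derivative $\Omega_r=\frac12(w_*\Phi_*'+w_*')$ is positive and satisfies
\[
\Omega_r^2=a_0^2+w_*w_*'\Phi_*'=\Omega^2+\Lambda^2,\qquad\text{where }\Lambda^2=\sum_{j=0}^ma_j^2 .
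\]
Choosing the origin of $r$ suitably, $\Omega=\Lambda\sinh r$. Put $P_j=a_j/\Lambda$ for $0\leq j\leq m$, so that $\sum_{j=0}^mP_j^2=1$, and put $\tau=\tanh(r/2)$. Integrating $\partial_r\nu_*=a_0/\Omega$ and $\partial_r h=1/\Omega$, we see that, up to errors $O(e^{-s/2})$ in $C^2$,
\begin{equation}\label{tail}
g=dr^2+\kappa^2\tau^{2P_0}dz^2+\sum_{j=1}^m\Big(\frac{\ell_j}{2\pi}\Big)^2\tau^{2P_j}d\theta_j^2,\qquad f=-\log\sinh r+\sum_{j=0}^mP_j\log\tau+\text{const},
\end{equation}
for some positive constants $\kappa,\ell_1,\dots,\ell_m$.

In particular $r=\kappa s+O(1)$. Also $\kappa=\lim_{s\to\infty}\Phi_*'\leq\eta\leq1/20$, so the errors are $O(e^{-10r})$. Hence $M_1$ is complete and asymptotically cylindrical, over the rectangular torus with sides $\ell_1,\dots,\ell_m$ and $2\pi\kappa$.

Write $\Delta_f=\Delta_g-\langle\nabla f,\nabla\,\cdot\,\rangle_g$. We have $\Delta_fR=-2|\Ric|^2$, $R\to0$ at infinity, and $R=1$ at a maximum point of $f$. The maximum principle gives $R>0$. This proves (i) for $M_1$ and for its finite covers.

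Let $r_2$ be the value of $r$ at $s=2$. Then
\begin{equation}\label{lengths}
\Lambda\sinh r_2=\Omega|_{s=2},\qquad \kappa=e^{\nu_*(2)}\tau(r_2)^{-P_0},\qquad \ell_1=2\pi e^{a_1h(2)+\gamma_1}\tau(r_2)^{-P_1}.
\end{equation}
So $\kappa$ and $\ell_1$ are continuous on $\cF$. For fixed arcs, $\Lambda$ is bounded above and away from zero, while $\Omega|_{s=2}$, $e^{\nu_*(2)}$ and $e^{\gamma_1}$ are comparable to $\sqrt\eps$. Therefore $\kappa$ is comparable to $\eps^{(1-P_0)/2}$, and $\ell_1$ to $\eps^{(1-P_1)/2}$. By \eqref{flux} the exponent $P_2$ is bounded away from $0$, so $P_0$ and $P_1$ are bounded away from $1$. We conclude that
\begin{equation}\label{tozero}
\kappa\to0\quad\text{and}\quad\ell_1\to0\qquad\text{as }\eps\to0,\text{ uniformly on }\cF .
\end{equation}

\subsection{Topology and holonomy}
Let $M_N$ be the cover of $M_1$ obtained by taking $z\in\R/2\pi N\Z$. The fundamental group of $\{s>0\}$ maps onto $\pi_1(M_N)$, because the complement has codimension two. Each $\theta_j$ circle bounds a disc, and $z$ is globally defined. So $\pi_1(M_N)=\Z$.

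The manifold $M_N$ deformation retracts onto $\{s=0\}$. This set is a cycle of $mN$ closed orientable $m$-manifolds, one over each closed arc. They are copies of $\mathbb S^2$ if $m=2$ and of $\mathbb S^3\times T^{m-3}$ if $m\geq3$, and they meet along tori of dimension $m-2$. The Mayer--Vietoris sequence gives $H_m(M_N)=\Z^{mN}$, which proves (iii).

Let $e_j$ be the unit vector along $\partial_{\theta_j}$ and let $v$ be tangent to the base. The curvature operator of \eqref{ansatz} acts by
\[
e_i\wedge e_j\mapsto-\langle\nabla u_i,\nabla u_j\rangle_g\,e_i\wedge e_j,\qquad e_1\wedge v\mapsto-e^{-u_1}\,e_1\wedge\nabla^g_v\nabla^g e^{u_1}.
\]
By \eqref{tail}, for $i,j\geq1$ and up to errors $O(e^{-10r})$,
\[
\langle\nabla u_i,\nabla u_j\rangle_g=\frac{P_iP_j}{\sinh^2r},\qquad e^{-u_1}\nabla^2_ge^{u_1}(\partial_r,\partial_r)=\frac{P_1(P_1-\cosh r)}{\sinh^2r}.
\]
These are nonzero for large $r$, by \eqref{flux}. The holonomy algebra contains the image of the curvature operator. So at such a point it contains all $e_i\wedge e_j$, and $e_1\wedge v'$ for some nonzero $v'$ tangent to the base. These elements generate a standard $\mathfrak{so}(n-1)$, which is a maximal subalgebra of $\mathfrak{so}(n)$.

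Suppose that the holonomy algebra is $\mathfrak{so}(n-1)$. Then the universal cover has a parallel unit vector field $Z$, unique up to sign and hence invariant under $T^m$. Each $\langle Z,\partial_{\theta_j}\rangle$ is then constant, and it is zero because $\partial_{\theta_j}$ vanishes somewhere. At a point over a corner, however, the vectors fixed by the isotropy group are tangent to the orbit. So $Z$ vanishes there, a contradiction. Since $M_N$ is orientable, (ii) follows.

\subsection{The range of the lengths}

\begin{lemma}\label{LE_ivt}
Fix the arcs, and let $\lambda$ be either $\kappa$ or $\ell_1$. Then $\lambda$ takes on $\cF$ every positive value $\lambda_0$ smaller than its minimum over $\cF\cap\{\eps=\eps_0\}$.
\end{lemma}

\begin{proof}
By \eqref{tozero} there is $\eps_1\in(0,\eps_0)$ with $\lambda<\lambda_0$ on $\cF\cap\{\eps=\eps_1\}$. Extend $\lambda$ continuously from the compact set $\cF\cap\{\eps\geq\eps_1\}$ to $[\eps_1,\eps_0]\times\K$. Let $\Pi$ be the nearest point projection of $\R$ onto $[\eps_1,\eps_0]$. The map
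\[
(\eps,\varphi)\mapsto\big(\Pi(\eps+\lambda_0-\lambda(\eps,\varphi)),\,\T(\eps,\varphi)\big)
\]
has a fixed point, which lies in $\cF$. The sign of $\lambda_0-\lambda$ excludes $\eps=\eps_1$ and $\eps=\eps_0$. Hence $\lambda=\lambda_0$ there.
\end{proof}

\begin{lemma}\label{LE_limit}
As $p_1\to1$, one has $\ell_1\to4\pi$ uniformly on $\cF\cap\{\eps=\eps_0\}$.
\end{lemma}

\begin{proof}
Consider a sequence of fixed points with $\eps=\eps_0$ and $p_1\to1$. After a rotation in $z$, all the corners converge to one point $x_*$. Away from $x_*$ we have $U_1\to\log s$, $U_j\to0$ for $j\geq2$, and $E\to1$. The estimates of Section \ref{SecSolve} do not depend on the arcs. So a subsequence of the solutions converges in $C^2_{\rm loc}$ away from $x_*$, and the limit obeys the same bounds with $\cZ=\{x_*\}$.

For $j\geq2$ the limit has $a_j=0$ by \eqref{flux}. Then $\cL y_j=0$, and so $y_j=0$. We are left with a solution of \eqref{system} with $m=1$ and $Q=0$. For $s<1$ it satisfies
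\[
L_4W=\eps_0e^{\varphi_1},\qquad L_3y_1=-\frac{W_s}{sW}-\frac{\nabla W\cdot\nabla y_1}{W},\qquad L_2\varphi_1=-\frac{2\,\partial_sy_1}{s}-|\nabla y_1|^2 .
\]
Here $L_k$ is the Laplacian of $\R^{k-1}\times\mathbb S^1$ on functions radial in the first factor, and bounded solutions have removable point singularities. Elliptic regularity shows in turn that $W$, $y_1$ and $\varphi_1$ are $C^{2,1/2}$ across $x_*$.

As in Subsections \ref{SubSmooth} and \ref{SubEnd}, the limit defines a smooth, complete, normalized, asymptotically cylindrical soliton of dimension three with $R>0$. It satisfies \eqref{decay}, so by \cite{CMM} it is a quotient of a product of a line and a cigar. The potential is bounded above, so it is constant along the line, and the cigar is the normalized one. The Killing field $\partial_{\theta_1}$ has zeros and rotates with unit speed around them, so it is the rotation of $\Sigma^2$. Its circumference is therefore $4\pi$.

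Finally, the quantities in \eqref{lengths} converge along the subsequence, since $\gamma_1$ can be computed at the midpoint of $I_1$. Hence $\ell_1\to4\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH_exist}]
Given $\ell<4\pi$, use Lemma \ref{LE_limit} to choose arcs for which $\ell_1>\ell$ on $\cF\cap\{\eps=\eps_0\}$. Lemma \ref{LE_ivt} gives an element of $\cF$ with $\ell_1=\ell$. The corresponding solitons $M_N$ satisfy (i)--(iii), and the rotation in $\theta_1$ gives (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH_same}]
Fix any arcs. For $N$ large, Lemma \ref{LE_ivt} gives an element of $\cF$ with $\kappa=2/N$. Then $M_N$ is asymptotically cylindrical over the rectangular torus with sides $\ell_1,\dots,\ell_m$ and $2\pi N\kappa=4\pi$. So is $\Sigma^2\times T^m$, where $T^m$ is the rectangular torus with sides $\ell_1,\dots,\ell_m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
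Take the universal cover of $M_1$, that is, let $z\in\R$. As above, its $m$-th homology group has infinite rank. The function $|\nabla z|_g=e^{-\nu}$ is bounded, and the end of $M_1$ is asymptotically cylindrical. So a ball of large radius $r$ lies between two sets of the form $\{s\leq cr,\ |z|\leq cr\}$, with constants $c$ independent of $r$. Its volume is therefore comparable to $r^2$.
\end{proof}

\section{Rigidity: proof of Theorem \ref{TH_rigid}}\label{SecRigid}

In this section all operators refer to $g$. As before, $R\geq0$ by the maximum principle, so $|\nabla f|\leq1$. Let $X$ be the generator of the action, with period $2\pi$. Set $a=|X|$, $S=\{a=0\}$ and $A=\ell/2\pi$.

Since $X^\flat\wedge dX^\flat=0$, the endomorphism $\nabla X$ has rank two on $S$. So $S$ has codimension two, and $|\nabla a|\to1$ at $S$ because the action is effective. Outside $S$ the metric is locally a warped product with fiber $a^2d\theta^2$, and the $(X,X)$ component of \eqref{soliton} reads $\Delta_f\log a=0$. By the maximum principle $A>0$, the set $S$ is compact, and $t:=\log(A/a)$ is positive on $M\setminus S$. Since $\Delta_fe^f=-Re^f\leq0$, and both $t$ and $e^f$ tend to zero at infinity, we also get
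\begin{equation}\label{barrier}
t\leq Ce^f\qquad\text{outside a compact set.}
\end{equation}

Let $y=|\nabla t|$. The unit vector $X/a$ is an eigenvector of $\nabla^2t$ with eigenvalue $-y^2$. Where $y>0$, the Bochner formula and Kato's inequality on $X^\perp$ give
\begin{equation}\label{kato}
y\,\Delta_fy=|\nabla^2t|^2-|\nabla y|^2\geq y^4 .
\end{equation}
Equality holds only if $\nabla^2t$ vanishes on the vectors orthogonal to $X$ and $\nabla t$. Consider
\[
\Psi=\frac{y}{\sinh t}=\frac{2A|\nabla a|}{A^2-a^2},\qquad \mathcal A\,u=\dv\big(e^{-f}\sinh^2t\,\nabla u\big).
\]
Since $\Delta_f\sinh t=y^2\sinh t$, inequality \eqref{kato} says that $\mathcal A\Psi\geq0$ where $\Psi>0$. Moreover $\mathcal A\coth t=0$, and $\coth t\to+\infty$ at infinity.

The function $\Psi$ tends to $2/A$ at $S$. It is bounded at infinity by the local Cheng--Yau estimate $|\nabla t|\leq Ct$ for positive $f$-harmonic functions \cite{Li}; this applies because $\Ric+\nabla^2f-df\otimes df\geq-g$. Applying the maximum principle to $\Psi-\delta\coth t$ and letting $\delta\to0$, we obtain $\Psi\leq2/A$. By the strong maximum principle, either $\Psi<2/A$ on $M\setminus S$ or $\Psi\equiv2/A$.

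Suppose first that $\Psi<2/A$. Let $B$ be a compact neighborhood of $S$, and let $\Psi_0=\max_{\partial B}\Psi<2/A$. The same argument gives $\Psi\leq\Psi_0$ outside $B$, that is,
\[
|\nabla\log\tanh(t/2)|\leq\Psi_0 .
\]
We integrate this along a gradient line of $-f$ going to infinity. Since $|\nabla f|\to1$, we get $\log t\geq(\Psi_0+o(1))f$ along it. Comparison with \eqref{barrier} gives $\Psi_0\geq1$. Hence $A<2$, that is, $\ell<4\pi$.

Suppose now that $\Psi\equiv2/A$. Then $|\nabla a|=1-a^2/A^2>0$, and equality holds in \eqref{kato}. It follows that the plane field spanned by $X$ and $\nabla a$ is parallel. It is the image of $\nabla X$, so it extends smoothly across $S$. By de Rham's theorem the universal cover splits as the product of the cigar $dr^2+A^2\tanh^2(r/A)\,d\theta^2$ with another steady soliton, and $f$ splits as a sum.

Since $R\to0$ at infinity, the second factor is scalar flat, hence Ricci flat. Its potential has parallel gradient and is bounded above, so it is constant. The normalization at the tip of the cigar then reads $4/A^2=1$. Thus $\ell=4\pi$ and the cigar is $\Sigma^2$. This concludes the proof of Theorem \ref{TH_rigid}.\qed

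\section{Appendix}

We prove here the two lemmas on the model and on the linear operators.

\begin{proof}[Proof of Lemma \ref{LE_model}]
Regard $s$ as the radial coordinate of $\R^2$. Then $G$ is the Green's function of $\R^2\times\mathbb S^1$ with $\Delta G=2\pi\delta$. Near the pole it equals $-1/(2\rho)$ plus a harmonic function. Thus $\dv(s\nabla U_j)=0$ for $s>0$, and (a) holds for $U_j$ by the decay of $K_0$.

The function $\frac12\log(\rho+t)$ is the potential of the half line $\{s=0,\ t<0\}$. Consequently, on a neighborhood of fixed size of any point of the axis, $U_j$ is a sum of
\begin{itemize}
\item a bounded multiple of $\log s$,
\item boundedly many terms $\pm\frac12\log(\rho+t)$ centered at corners,
\item an axisymmetric harmonic function, bounded independently of the arcs.
\end{itemize}
Since
\[
s\,\partial_s\tfrac12\log(\rho+t)=\frac{\rho-t}{2\rho},\qquad \partial_t\tfrac12\log(\rho+t)=\frac1{2\rho},
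\]
the statements on $U_j$ and $\sigma_j$ in (b), (c) and (d) follow, with scaled bounds on derivatives of every order.

With $w=s$, the condition $Q=0$ is $(\Phi_0)_\zeta=2s\sum_j(U_j)_\zeta^2$. The $\bar\zeta$-derivative of the right-hand side is the real function $-\sum_j|(U_j)_\zeta|^2$. So this equation is locally solvable for a real $\Phi_0$, and the third equation in \eqref{system} holds. In terms of $E$ it reads
\begin{equation}\label{logE}
s\,\partial_s\log E=\sum_j\sigma_j^2-1-\sum_j(s\,\partial_zU_j)^2,\qquad \partial_z\log E=2\sum_j\sigma_j\,\partial_zU_j .
\end{equation}
The period in $z$ is independent of $s$ and tends to zero at infinity, so $\Phi_0$ is single valued. Choosing the additive constant gives (a).

On the axis $\sigma_j$ is the indicator function of $I_j$. Hence \eqref{logE} gives (c), and it shows that $d\,|\nabla\log E|_{1,x}\leq C$ for $s\leq3$. For the pair $\frac12\log(\rho\pm t)$, the solution of \eqref{logE} is $E=1/\rho$. Adding smooth even functions to this pair changes $\nabla\log E$ by a bounded term, which proves (d).

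It remains to bound $E$ independently of the arcs. Since $\sum_j\sigma_j=1$, we have $\sum_j\sigma_j^2\geq0$ in any case, and we only need to control the last sum in the first equation of \eqref{logE}. We have
\[
s\,\partial_zU_j=sG(s,z-z_{j-1})-sG(s,z-z_j).
\]
Up to $O(s)$ and a sign, this is the increment over $I_j$ of the function $z'\mapsto s/\big(2\operatorname{dist}((s,z),(0,z'))\big)$. This function takes values in $[0,1/2]$ and has total variation at most $1$ on the circle. Hence $\sum_j(s\,\partial_zU_j)^2\leq\frac12+Cs$, and so
\[
-s\,\partial_s\log E\leq\tfrac32+Cs .
\]
Integrating from $s=3$ gives $E\leq Cs^{-3/2}$, which is the required bound where $s\geq d/2$. The gradient bound for $\log E$ extends it to the region $s<d/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LE_linear}]
The map is bounded by \eqref{products}. We identify even functions of $(s,z)$ with functions on $\R^{k-1}\times\mathbb S^1$ which are radial in the first factor. This respects the H\"older classes involved, and $L_k$ becomes the Laplacian.

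Let $\|F\|_\Y\leq1$, and let $v$ be the convolution of $F$ with the fundamental solution $\Gamma$. Near the origin, $\Gamma$ differs from the Newtonian kernel of $\R^k$ by a harmonic function. Since
\[
d(x)^{-3/2}\leq1+\sum_{x_j\in\cZ}|x-x_j|^{-3/2},\qquad \int_{\R^k}|x-y|^{1-k}|y|^{-3/2}\,dy=C|x|^{-1/2},
\]
we get $|v|+d^{1/2}|\nabla v|\leq C$ for $s\leq4$. Here $C$ depends only on the number of corners.

The part of $\Gamma$ with zero mean in $z$ decays like $e^{-s}$. So for $s\geq2$ the function $v$ differs from its mean $\langle v\rangle$ by $O(e^{-s/2})$. The mean solves $(s^{k-2}\langle v\rangle')'=s^{k-2}\langle F\rangle$, and therefore
\[
\langle v\rangle=c_0+ch_k+O(e^{-s/2}),\qquad |c_0|+|c|\leq C .
\]
Schauder estimates on balls of radius comparable to $d$ now show that $u=v-c_0-ch_k$ satisfies $\|u\|_\X\leq C$. This gives surjectivity and the bound on the inverse.

Finally, let $L_k(u+ch_k)=0$. Then $u+ch_k$ is harmonic across the corners, because it is bounded near them. Its mean is an entire radial harmonic function on $\R^{k-1}$, hence a constant, and it equals $ch_k+O(e^{-s/2})$. So $c=0$. Then $u$ is harmonic and tends to zero at infinity, so $u=0$.
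\end{proof}

\end{document}
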